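\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newtheorem{Ex}[thm]{Example}

\newcommand{\K}{\mathcal K}
\newcommand{\Oh}{\mathcal O}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\Win}{{\rm Win}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nin}{\noindent}
\newcommand{\mn}{\medskip\noindent}

\title{Variance in posets and polytopes with hard walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

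\begin{document}

\begin{abstract}
We prove upper bounds on the fluctuations of a uniform point of a polytope.
For the order polytope of any poset we establish the sharp inequality between
variance and window conjectured by Aires and Kahn.

Our main result holds for every convex body: the distances to the ``hard''
facets have a correlation matrix of bounded norm, whatever the dimension and
the number of facets. Its proof uses the recent solution of the
Kannan--Lov\'asz--Simonovits conjecture. It follows that variances in a random
linear extension are bounded by effective resistances. It also follows that on
any graph of bounded degree the covariance of a uniform real Lipschitz function
is at most a constant times that of the Gaussian free field. In particular the
hammock model of Brascamp, Lieb and Lebowitz (1975) has bounded variance on
$\Z^d$ for every $d\geq3$, and at most logarithmic variance on $\Z^2$.
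\end{abstract}

\maketitle

\section{Introduction: variance theorems}\label{Intro}

How far does an element of a partially ordered set stray from its average
position in a uniform linear extension? It is convenient to ask this in the
continuous setting. For a finite poset $P$, let $F$ be a uniform point of the
order polytope
\[
\Oh(P)=\{v\in[0,1]^P: v_x\le v_y \text{ whenever } x<y\};
\]
listing $P$ in increasing order of $F$ gives a uniform linear extension.
Following Aires and Kahn \cite{AK}, set
\[
H(x)=\E F(x),\qquad Q(x)=\max_{y<x}F(y),\qquad R(x)=\min_{y>x}F(y),\qquad
\Win(x)=\E[R(x)-Q(x)],
\]
where an empty maximum is $0$ and an empty minimum is $1$. Given the other
coordinates, $F(x)$ is uniform on its \emph{window} $[Q(x),R(x)]$, and so
\begin{equation}\label{lower}
\Var(F(x))\geq \Win^2(x)/12 .
\end{equation}

Lower bounds of this kind drive the balance theorems of \cite{AK}. Several of
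the problems discussed there have since been settled: Aires \cite{Aires} proved
the Kahn--Saks Conjecture, and Haqi \cite{Haqi} resolved conjectures on gaps
between average heights (see also \cite{ACPP}). Upper bounds on variance have
been less accessible. The following is \cite[Conjecture~3.1]{AK}.

\begin{conj}\label{CAK}
$\Var(F(x))=O(\Win(x))$, uniformly in $P$ and $x$.
\end{conj}

\nin
As Aires and Kahn point out, it was not even known that a window of order
$1/|P|$ forces the variance to tend to zero. Our first result is the sharp form
of Conjecture~\ref{CAK} proposed in \cite[Conjecture~12.8]{AK}.

\begin{thm}\label{TWin}
For every $P$ and $x\in P$,
\[
\Var(F(x))\le \frac{\Win(x)\,H(x)(1-H(x))}{2+\Win(x)} .
\]
\end{thm}

\nin
With \eqref{lower}, this says that $F(x)$ is concentrated exactly when its
window is small.

Theorem~\ref{TWin} is tight for chains. When there are many routes from $x$ to
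the ends of $P$ one expects something closer to \eqref{lower}, and our second
result confirms this. Call a cover relation $x\lessdot y$
\emph{$\delta$-tight} if
\[
\pr(R(x)=F(y))\geq\delta\qquad\text{and}\qquad \pr(Q(y)=F(x))\geq\delta .
\]
Form an electrical network on $P\cup\{o\}$, where $o$ is a new vertex, as
follows. Join $x$ to $y$ when $x\lessdot y$ is $\delta$-tight, join $x$ to $o$
when $x$ is minimal or maximal, and in either case give the edge resistance
$\Win^2(x)$. Write $\Res_\delta$ for effective resistance in this network.

\begin{thm}\label{TNet}
For each $\delta>0$ there is a $C$ such that, for every $P$ and $x,y\in P$,
\[
\Var(F(x))\le C\,\Res_\delta(x,o)\qquad\text{and}\qquad
\Var(F(x)-F(y))\le C\,\Res_\delta(x,y).
\]
\end{thm}

\nin
For periodic grids of dimension at least three this shows that \eqref{lower}
has the right order; see Example~\ref{Egrid}.

The difficulty behind Theorem~\ref{TNet} is an old one in statistical mechanics.
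A random surface on a graph is a random function $\vp$ on its vertices, with
density proportional to $\exp[-\sum_{xy}U(\vp(x)-\vp(y))]$. If $U''$ is bounded
below by a positive constant, then the Brascamp--Lieb Inequality \cite{BL} bounds
variances by effective resistances. But the inequality says nothing about uniform
measure on a polytope, whose logarithm has no curvature.

The standard test case, going back to Brascamp, Lieb and Lebowitz \cite{BLL}, is
the \emph{hammock}: $U=0$ on $[-1,1]$ and $U=\infty$ elsewhere, so that $\vp$ is
a uniform Lipschitz function. The expected behavior is bounded variance on $\Z^d$
for $d\geq3$ and logarithmic variance on $\Z^2$. Mi{\l}o\'s and Peled \cite{MiP}
proved the logarithmic \emph{lower} bound on the two-dimensional torus. Upper
bounds are known for several other degenerate potentials, through work of
Magazinov and Peled \cite{MaP}, Dario \cite{Dario} and Sellke \cite{Sellke}, and
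for integer-valued Lipschitz functions in high dimension \cite{Peled}. None of
these results covers the hammock.

Let $G=(V,E)$ be a finite connected graph and $B$ a nonempty proper subset of
$V$. Let $\Gamma$ be the inverse of the Laplacian of $G$ with the rows and columns
of $B$ deleted. This is the covariance of the Gaussian free field vanishing on $B$.

\begin{thm}\label{TLip}
For each $\Delta$ there is a $C$ with the following property. If the vertices
outside $B$ have degree at most $\Delta$, and $\vp$ is uniform on
\[
\{\vp\in\R^V:\ \vp|_B=0,\ |\vp(x)-\vp(y)|\le1\ \ \forall xy\in E\},
\]
then $\Cov(\vp)\preceq C\,\Gamma$. In particular, for a box of side $L$ in $\Z^d$
with zero boundary values, $\Var(\vp(x))$ is $O(\log L)$ if $d=2$ and $O_d(1)$ if
$d\geq3$.
\end{thm}

\nin
On the two-dimensional torus pinned at one vertex this matches the bound of
\cite{MiP}.

Theorems~\ref{TNet} and \ref{TLip} are both consequences of a single statement
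about convex bodies, Theorem~\ref{TWall}, which is the main result of the paper.

\mn
\emph{Remarks.}
1. Theorem~\ref{TWin} uses only classical tools. Theorem~\ref{TWall}, and with it
Theorems~\ref{TNet} and \ref{TLip}, depends on the Kannan--Lov\'asz--Simonovits
(KLS) conjecture \cite{KLS}, whose proof appears in the recent preprint of Bizeul,
Klartag and Lehec \cite{BKL}.

\nin
2. The constants $C$ come from Ramsey's Theorem and are very large.

\nin
3. We make no progress on the 1/3--2/3 Conjecture, which remains open.

\mn
\textbf{Outline.}
Section~\ref{Walls} states Theorem~\ref{TWall} and describes its proof.
Sections~\ref{LC} and \ref{Corr} give the background on log-concavity and
correlation, including a criterion for hardness. Section~\ref{Windows} proves
Theorem~\ref{TWin}, and Section~\ref{Cons} derives Theorems~\ref{TNet} and
\ref{TLip} from Theorem~\ref{TWall}. The proof of Theorem~\ref{TWall} occupies
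Sections~\ref{Layers}--\ref{Stiff}. Sections~\ref{Examples} and \ref{Problems}
contain examples and problems.

\mn
\textbf{Usage.}
A \emph{body} is a compact convex subset of some $\R^n$ with nonempty interior.
We use $|\cdot|$ for volume and for Euclidean length, and $\|\cdot\|$ for the
Hilbert--Schmidt norm of a matrix or tensor. For symmetric matrices, $M\preceq M'$
means that $M'-M$ is positive semidefinite. A random vector is \emph{isotropic} if
it has mean zero and covariance $I$. We write $\wedge$ and $\vee$ for
coordinatewise minimum and maximum, and $W_2$ for quadratic Wasserstein distance.
For electrical networks see \cite{LP}.

\section{Walls}\label{Walls}

Let $X$ be uniform on a body $\K$. A \emph{wall} of $\K$ is a nonconstant affine
function $s$ that is nonnegative on $\K$. Two walls are \emph{distinct} if they
are not proportional. We usually write $s$ for the random variable $s(X)$. Its
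density $\rho$ is log-concave, and we set $\rho(0)=\lim_{t\downarrow0}\rho(t)$.
For $A\geq0$, say $s$ is \emph{$A$-hard} if
\begin{equation}\label{hard}
\rho(t)\le\rho(0)\exp[At/\E s]\qquad\forall t\geq0 .
\end{equation}
Then $\rho(0)>0$, so $\K\cap\{s=0\}$ is a facet. For instance, the facets of a
cube or a simplex are $0$-hard. The sides of a regular $m$-gon are not $A$-hard
once $m$ is large.

Condition \eqref{hard} concerns one one-dimensional marginal at a time.
Nonetheless it controls the joint behavior of the walls.

\begin{thm}\label{TWall}
For each $A$ there is a $C$ such that, if $s_1,\ldots,s_m$ are distinct $A$-hard
walls of a body, then for all real $t_1,\ldots,t_m$,
\[
\Var\Big(\sum t_is_i\Big)\le C\sum t_i^2\,\Var(s_i)\le C\sum t_i^2\,(\E s_i)^2 .
\]
\end{thm}

\nin
(The second inequality is Lemma~\ref{L1d}(c).)

Here is the idea. Take $X$ isotropic, and let $\Lambda$ be the norm of the Gram
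matrix of the unit normals $a_i$. If $\Lambda$ is large, then a cheap linear tilt
of the measure changes the means of many $s_i$'s. We make two observations about
such a tilt.

First, it cannot simply translate the law of $s_i$, since it moves very little
mass near $s_i=0$. This is Lemma~\ref{Llayer}.

Second, by the Poincar\'e inequality, its failure to act as a translation is
governed by the \emph{cubes} $|\ip{a_i}{a_j}|^3$. Their sum over $j$ is much
smaller than $\Lambda$ unless many normals have a substantial common component,
and Lemma~\ref{Lcluster} rules that out.

The two observations are compatible only if $\Lambda$ is bounded.

\section{Log-concavity}\label{LC}

We will use Pr\'ekopa's Theorem, that marginals of log-concave functions are
log-concave, and the following standard facts (see \cite[Section~5]{LV}).

\begin{lemma}\label{L1d}
Let $Z$ be a real random variable with log-concave density $\rho$ and standard
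deviation $\sigma$. Then

\nin
{\rm (a)} $\rho\le1/\sigma$ and $\rho(\E Z)\geq1/(8\sigma)$;

\nin
{\rm (b)} $\pr(Z\geq\E Z)\geq1/e$;

\nin
{\rm (c)} if $Z\geq0$ then $\sigma\le\E Z$.

\nin
Moreover, there are universal $C,c>0$ such that

\nin
{\rm (d)} every isotropic log-concave density on $\R^2$ is at most $Ce^{-c|v|}$ at $v$.
\end{lemma}

\begin{lemma}\label{Lsmall}
If $Z$ is a nonnegative concave function of a uniform point of a body, and
$\E Z>0$, then $\pr(Z\le t)\le t/\E Z$ for all $t>0$.
\end{lemma}

\nin
\emph{Proof.}
The function $S(t)=\pr(Z>t)$ is log-concave with $S(0)=1$. So $S(jt)\le S(t)^j$
for integers $j\geq0$, and $\E Z\le t\sum_{j\geq0}S(jt)\le t/(1-S(t))$.
\qed

\medskip
The rest of this section is needed only for Theorem~\ref{TWall}. The essential
input is the KLS theorem.

\begin{thm}[\cite{BKL}]\label{TKLS}
There is a universal $K$ such that, if $X$ has a log-concave density on $\R^n$
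with $\Cov(X)\preceq\sigma^2I$, then for every locally Lipschitz $g$,
\[
\Var(g(X))\le K\sigma^2\,\E|\nabla g(X)|^2\qquad\text{and}\qquad
\E|g(X)-\E g(X)|\le K\sigma\,\E|\nabla g(X)| .
\]
\end{thm}

\nin
(For the equivalence of the two forms, up to the value of $K$, see \cite{Milman}.)

We also need two facts about transport. Part (a) is due to Brenier \cite{Brenier}
and Caffarelli \cite{Caff}, and part (b) is immediate from \cite[Theorem~1]{Peyre}.

\begin{thm}\label{Ttrans}
{\rm (a)} The $W_2$-optimal coupling of the uniform measures on bodies
$\K,\K'\subset\R^n$ is given by a smooth diffeomorphism $T$ between their
interiors. The matrix $\nabla T$ is symmetric and positive definite, with
determinant $|\K'|/|\K|$.

\nin
{\rm (b)} If $\Var_\mu(f)\le C_0\int|\nabla f|^2d\mu$ for all smooth $f$, then
$W_2^2(\mu,g\mu)\le4C_0\Var_\mu(g)$ for every probability density $g$ with
respect to $\mu$.
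\end{thm}

The last tool is the vector field that implements an infinitesimal tilt. Its use
in variance estimates is familiar; see e.g.\ Klartag \cite{Klartag}.

\begin{lemma}\label{Lfield}
Let $X$ be isotropic and uniform on $\K\subset\R^n$, and let $u$ be a unit vector.
There is a $\zeta$ in the Sobolev space $H^1(\K;\R^n)$, with normal component zero
on $\partial\K$, such that $\E|\zeta(X)|^2\le K$, $\E\|\nabla\zeta(X)\|^2\le1$ and
\begin{equation}\label{stein}
\E[\ip uX\,g(X)]=\E\ip{\zeta(X)}{\nabla g(X)}\qquad\text{for all smooth } g .
\end{equation}
\end{lemma}

\nin
\emph{Proof.}
If $\partial\K$ is smooth, take $\zeta=\nabla w$, where $w$ solves
$-\operatorname{div}\nabla w=\ip ux$ with Neumann boundary conditions. Then
\eqref{stein} is Green's formula. Taking $g=w$ in it and using Theorem~\ref{TKLS}
gives $\E|\zeta|^2\le\Var(w)^{1/2}\le(K\,\E|\zeta|^2)^{1/2}$. Since $\K$ is convex,
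Reilly's formula \cite[Theorem~3.1.1.1]{Grisvard} gives
$\E\|\nabla^2w\|^2\le\E\ip uX^2=1$.

In general, approximate $\K$ from outside by smooth bodies, subtracting from
$\ip ux$ its mean on each of them, and let $\zeta$ be a weak limit in $H^1(\K)$ of
the resulting fields. The two bounds and \eqref{stein} pass to the limit. By
Green's formula, \eqref{stein} forces the normal trace of $\zeta$ to vanish.
\qed

\section{Correlation}\label{Corr}

The only correlation inequality we need is the following case of Preston's
continuous version \cite{Preston} of the FKG and Holley inequalities.

\begin{thm}\label{TFKG}
Let $\K,\K'\subset\R^n$ be bodies such that $v\wedge v'\in\K$ and $v\vee v'\in\K'$
whenever $v\in\K$ and $v'\in\K'$. Then the average of a bounded increasing function
over $\K$ is at most its average over $\K'$.
\end{thm}

It yields a criterion for hardness that covers both of our applications. Let $V$
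be a finite set, $o\in V$, and $D$ a set of ordered pairs of distinct elements of
$V$. Suppose that
\begin{equation}\label{diff}
\{\vp\in\R^V:\ \vp(o)=0,\ \ \vp(v)-\vp(w)\le c_{vw}\ \ \forall(v,w)\in D\}
\end{equation}
is a body in $\R^{V\setminus\{o\}}$, and let $\vp$ be uniform on it. A pair
$(x,y)\in D$ gives the wall $s=c_{xy}+\vp(y)-\vp(x)$. The other upper bounds on
$\vp(x)$ exceed the one imposed by $y$ by
\[
N=\min\{c_{xz}+\vp(z):(x,z)\in D,\ z\neq y\}-c_{xy}-\vp(y),
\]
where $N=\infty$ if there are no others. We call $\E N_+$ the \emph{margin} of $s$.

\begin{lemma}\label{Lmargin}
A wall $s$ with margin $M>0$ is $(\E s/M)$-hard.
\end{lemma}

\nin
\emph{Proof.}
As in Shepp's proof of the XYZ Theorem \cite{Shepp}, we move the origin to $y$.
The function $\psi=\vp-\vp(y)$ is uniform on the polytope \eqref{diff} with $o$
replaced by $y$, and $N$ is an increasing concave function of $\psi$. Let
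$\K_t\subset\R^{V\setminus\{x,y\}}$ be the section $\psi(x)=c_{xy}-t$ of this
polytope, so that $\rho(t)$ is proportional to $|\K_t|$.

A point of $\K_t$ at which $N\geq0$ also lies in $\K_0$. This settles the case
$N=\infty$, and in any case shows that $\min s=0$.

For $0<t'<t<\max s$, Theorem~\ref{TFKG} applies to $(\K_t,\K_{t'})$. So
$M(t):=\E[N_+\mid s=t]$ is nonincreasing, and $M(0+)\geq M$. On $\K_t$ the function
$N+t$ is nonnegative, concave and at least $N_+$. Hence, for small $t$,
Lemma~\ref{Lsmall} gives
\[
\rho(0)/\rho(t)\geq\pr(N+t>t\mid s=t)\geq1-t/M(t).
\]
Thus $\rho(0)>0$, and the concave function $\log\rho$ has right derivative at most
$1/M$ at $0$.
\qed

\section{Windows}\label{Windows}

Here we prove Theorem~\ref{TWin}. Fix $x$ and write
\[
\xi=F(x),\qquad H=H(x),\qquad q=\xi-Q(x),\qquad r=R(x)-\xi,\qquad
\omega=\Win(x)/2 .
\]
Given the other coordinates, $q+r$ is fixed and $q$ is uniform on $[0,q+r]$. So
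$\E q=\E r=\omega$ and
\begin{equation}\label{resample}
\Cov(\xi,q-r)=\E(q+r)^2/6=\E q^2/2 .
\end{equation}

\begin{claim}\label{Cl1}
$\Cov(\xi,q)\geq\omega\,\Var(\xi)/H$.
\end{claim}

\begin{claim}\label{Cl2}
$\E q^2\le2\omega^2/(1+\omega)$.
\end{claim}

These suffice. Claim~\ref{Cl1} for the dual poset says that
$-\Cov(\xi,r)\geq\omega\Var(\xi)/(1-H)$. Adding the two versions and using
\eqref{resample} and Claim~\ref{Cl2} gives
\[
\frac{\omega\,\Var(\xi)}{H(1-H)}\le\frac{\omega^2}{1+\omega},
\]
which is the theorem.

\mn
\emph{Proof of Claim~\ref{Cl1}.}
Given $\xi=t\in(0,1)$, the vector $F/t$ is uniform on the set $\K_t$ of
order-preserving maps $v:P\to[0,1/t]$ with $v_x=1$. For $t>t'$,
Theorem~\ref{TFKG} applies to $(\K_t,\K_{t'})$. So $\E[Q(x)/t\mid\xi=t]$ is
nonincreasing in $t$, and $\E[q/t\mid\xi=t]$ is nondecreasing.

Now reweight the law of $\xi$ by $\xi/H$. Two nondecreasing functions of one real
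variable are positively correlated, so
\[
\E[\xi q]/H\geq(\E\xi^2/H)(\E q/H).
\]
This rearranges to the claim.
\qed

\mn
\emph{Proof of Claim~\ref{Cl2}.}
We first show that
\begin{equation}\label{Slc}
S(\tau):=\pr(q>1-e^{-\tau})\ \text{ is log-concave on }[0,\infty).
\end{equation}
We use logarithmic coordinates, as is often done for unconditional bodies
(e.g.\ \cite{CFM}), but measure from both ends of $[0,1]$. Let $D=\{y:y<x\}$ and
$U=P\setminus(D\cup\{x\})$. On the event in \eqref{Slc} write
\[
F(y)=e^{\alpha_y}\ \ (y\in D),\qquad F(z)=1-e^{\beta_z}\ \ (z\in U),\qquad
F(x)=1-e^{-\tau}(1-p).
\]
Since $D$ is an ideal, the event is described, up to a null set, by
$\alpha,\beta\le0$, $0<p<1$ and the following conditions:
\begin{itemize}
\item linear inequalities, for the relations inside $D$ and inside $U$;
\item $e^{\alpha_y}+e^{\beta_z}\le1$ for $y\in D$ and $z\in U$ with $y<z$;
\item $\alpha_y\le-\tau+\log p$ for $y<x$, and $\beta_z\le-\tau+\log(1-p)$ for $z>x$.
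\end{itemize}
These define a convex set of $(\tau,p,\alpha,\beta)$, and the Jacobian
$\exp[-\tau+\s\alpha_y+\sum\beta_z]$ is log-linear. So \eqref{Slc} follows from
Pr\'ekopa's Theorem.

Let $k=1/\omega-1$. The function $\log S(\tau)+k\tau$ is concave and vanishes at
$0$. Therefore
\[
g(w):=\pr(q>w)-(1-w)^k
\]
is nonnegative on an initial segment of $[0,1]$ and nonpositive thereafter. Also
$\int_0^1g=\omega-1/(k+1)=0$. It follows that $\int_0^1wg(w)\,dw\le0$, that is,
\[
\E q^2\le\int_0^12w(1-w)^k\,dw=\frac2{(k+1)(k+2)}=\frac{2\omega^2}{1+\omega}.
\]
\qed

\section{Consequences}\label{Cons}

In this section we assume Theorem~\ref{TWall}. In each application
Lemma~\ref{Lmargin} supplies the hard walls, and the coefficients $t_i$ come from a
flow of minimum energy.

\mn
\emph{Proof of Theorem~\ref{TNet}.}
The order polytope has the form \eqref{diff}, with $F(o)=0$. Its constraints are
$F(x)-F(y)\le0$ for $x\lessdot y$, and $0\le F(x)-F(o)\le1$ for all $x$.

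Let $x\lessdot y$ be $\delta$-tight. Put $s=F(y)-F(x)$, $W=R(y)-Q(y)$, and let $J$
be the indicator of $\{Q(y)=F(x)\}$. Conditioning on the coordinates other than
$F(y)$ and using Lemma~\ref{Lsmall}, we have
\[
t/\E s\geq\pr(s\le t)\geq\E[J\min\{1,t/W\}].
\]
Dividing by $t$, letting $t\downarrow0$ and applying Cauchy--Schwarz gives
$1/\E s\geq\E[J/W]\geq\delta^2/\Win(y)$. Together with the dual argument, this shows
\begin{equation}\label{Es}
\E s\le\delta^{-2}\min\{\Win(x),\Win(y)\}.
\end{equation}

Next consider the margin of $s$. By tightness, $\pr(N>0)\geq\delta$. Since $N+F(y)$
is a function of the coordinates other than $F(y)$,
\[
\pr(0<N\le t)\le\E\min\{1,t/W\}=\pr(F(y)-Q(y)\le t)\le2t/\Win(y),
\]
again by Lemma~\ref{Lsmall}. Taking $t=\delta\Win(y)/4$ gives
$\E N_+\geq\delta^2\Win(y)/8$. So $s$ is $8\delta^{-4}$-hard, by \eqref{Es} and
Lemma~\ref{Lmargin}.

If $x$ is minimal, then $F(x)$ has a nonincreasing density. So it is a $0$-hard
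wall, and its mean is $\Win(x)/2$. The same holds for $1-F(x)$ if $x$ is maximal.

Thus the edges of the network correspond to distinct $8\delta^{-4}$-hard walls. Up
to sign and an additive constant, each of these walls is the increment of $F$ along
its edge, and its squared mean is at most $\delta^{-4}$ times the resistance of the
edge. For $x,y\in P\cup\{o\}$ and any unit flow from $y$ to $x$, the difference
$F(x)-F(y)$ is the sum of the increments weighted by the flow. By
Theorem~\ref{TWall}, its variance is at most $C(\delta)$ times the energy of the
flow. The least such energy is $\Res_\delta(x,y)$.
\qed

\mn
\emph{Proof of Theorem~\ref{TLip}.}
Identify $B$ to a single vertex $o$, and discard loops and repeated edges. This
leaves the law of $\vp$ unchanged and increases $\Gamma$ by at most a factor
$\Delta$. The polytope now has the form \eqref{diff}.

Set $\eta=1/(4\Delta)$. We first check that
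\begin{equation}\label{apart}
\pr(\vp(z)-\vp(y)\geq\eta)\geq1/8\qquad\text{for all distinct } y,z .
\end{equation}
Choose $v\in\{y,z\}\setminus\{o\}$. The increment of $\vp$ along an edge has an even
log-concave density on $[-1,1]$. So its absolute value exceeds $1-2\eta$ with
probability at most $2\eta$. Hence, with probability at least $1/2$, the interval
available to $\vp(v)$ given the other coordinates has length at least $4\eta$.
Conditionally on this, $|\vp(z)-\vp(y)|\geq\eta$ with probability at least $1/2$.
The symmetry $\vp\mapsto-\vp$ now gives \eqref{apart}.

Write each edge as $xy$ with $x\neq o$, and consider the wall $s=1+\vp(y)-\vp(x)$,
which has mean $1$. For this wall, $N$ is the minimum of $\vp(z)-\vp(y)$ over the
neighbors $z\neq y$ of $x$. Work in the coordinates $\vp-\vp(y)$, and apply
Theorem~\ref{TFKG} to the whole polytope and the part on which some of the events in
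\eqref{apart} hold. This shows that conditioning on some of these events (with $y$
fixed) does not decrease the probability of another. So
$\pr(N\geq\eta)\geq8^{-\Delta}$, and $s$ is $(8^\Delta/\eta)$-hard by
Lemma~\ref{Lmargin}.

Finally, let $c\in\R^{V\setminus\{o\}}$. If $j$ is a flow with divergence $c$ away
from $o$, then $\ip c\vp=\sum_{xy}j_{xy}(\vp(x)-\vp(y))$. So Theorem~\ref{TWall}
gives $\Var\ip c\vp\le C\sum j_{xy}^2$. By Thomson's Principle, the minimum of this
sum over $j$ is $\ip c{\Gamma c}$. The assertions for $\Z^d$ follow from the standard
estimates for its Green function \cite{LP}.
\qed

\section{Layers}\label{Layers}

We turn to Theorem~\ref{TWall}. The statement is affinely invariant and is trivial
in dimension one. So \emph{in Sections~\ref{Layers}--\ref{Stiff}, $X$ is isotropic and
uniform on $\K\subset\R^n$, with $n\geq2$, and $C,c$ denote positive constants that
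depend only on $A$} (their values may change from line to line). We scale each wall
so that
\[
s(x)=\ell+\ip ax\qquad\text{with }|a|=1 .
\]

Fix an $A$-hard wall. By Lemma~\ref{L1d} and \eqref{hard} we have $\ell\geq1$,
$\rho\le1$ and $\rho(0)\geq e^{-A}\rho(\ell)\geq e^{-A}/8$. Concavity of $\log\rho$
then gives
\begin{equation}\label{rho}
c\le\rho\le1\ \text{ on }[0,1],\qquad
\rho(t+\tau)\le e^{A\tau}\rho(t)\ \ (t,\tau\geq0),\qquad
|\rho'|\le C\ \text{ a.e.\ on }[0,1/2].
\end{equation}

For $f\in H^1(\K)$, write $\|f\|_{H^1}^2=\E f(X)^2+\E|\nabla f(X)|^2$. The aim of this
section is the following bound, whose point is that it does not depend on $n$.

\begin{lemma}\label{Llayer}
If $f\in H^1(\K)$ has trace zero on the facet $\{s=0\}$, then for $0<\eps\le1/2$,
\[
\E\big[|f(X)|\,\mathbf 1_{\{s\le\eps\}}\big]\le C\eps^{5/4}\|f\|_{H^1}.
\]
\end{lemma}

We cannot just integrate along the direction $a$, since the chords of $\K$ in that
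direction may be very short. Instead we move entire sections. Write points of $\R^n$
as $(t,y)$, where $t=s(x)$ and $y$ is the projection of $x$ on $a^\perp$. For
$t\in[0,1]$, let $\mu_t$ be uniform measure on the body $\K_t=\{y:(t,y)\in\K\}$, whose
volume is $\rho(t)|\K|$. By \eqref{rho} and Lemma~\ref{L1d}(d), applied to
$(\ip aX,\ip zX)$,
\begin{equation}\label{moment}
\int\ip zy^2\,d\mu_t(y)\le C\qquad\text{for all unit } z\in a^\perp
\text{ and } t\in[0,1]
\end{equation}
(the case $t=0$ follows by continuity). So the means of the $\mu_t$ are bounded, and
Theorem~\ref{TKLS} applies to them with $\sigma\le C$.

\begin{lemma}\label{Lmove}
Let $t,\tau\in[0,1/2]$, and let $T$ be the optimal map from $\mu_t$ to $\mu_1$. For
$\lambda\in[0,1]$ put $T_\lambda(y)=(1-\lambda)y+\lambda T(y)$. Then

\nin
{\rm (a)} $\int|T(y)-y|^2\,d\mu_t(y)\le C$;

\nin
{\rm (b)} the image of $\mu_t$ under $T_{\tau/(1-t)}$ is at most $e^{C\tau}\mu_{t+\tau}$.
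\end{lemma}

\nin
(Part (b) is McCann's concavity argument \cite{McCann}. In (a) we combine a Jacobian
estimate with an $L^1$ Poincar\'e inequality, as do Figalli, Maggi and Pratelli
\cite{FMP}.)

\mn
\emph{Proof.}
Let $\kappa_i=\kappa_i(y)>0$ be the eigenvalues of $\nabla T(y)$. Their product is
$\rho(1)/\rho(t)\geq c$. The map $T_\lambda$ is injective, and by convexity it sends
$\K_t$ into $\K_{t+\lambda(1-t)}$. Its Jacobian is
$\prod(1-\lambda+\lambda\kappa_i)\geq\prod\kappa_i^\lambda\geq c^\lambda$. With
\eqref{rho}, this gives (b).

For (a), Jensen's Inequality and \eqref{rho} give
\[
\int\sum_i\log(1-\lambda+\lambda\kappa_i)\,d\mu_t
\le\log\frac{|T_\lambda(\K_t)|}{|\K_t|}\le A\lambda .
\]
Hence $\int\sum_i[\lambda^{-1}\log(1-\lambda+\lambda\kappa_i)-\log\kappa_i]\,d\mu_t\le C$.
The summands are nonnegative, so letting $\lambda\downarrow0$ and using Fatou's Lemma
yields
\[
\int\Theta\,d\mu_t\le C,\qquad\text{where }\ \Theta=\sum_i(\kappa_i-1-\log\kappa_i).
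\]
Since $\kappa-1-\log\kappa\geq\frac14\min\{(\kappa-1)^2,|\kappa-1|\}$, we have
$\|\nabla T-I\|\le2\sqrt\Theta+4\Theta$. So $D(y):=T(y)-y$ satisfies
$\int\|\nabla D\|\,d\mu_t\le C$.

Apply the second inequality of Theorem~\ref{TKLS} to $\ip gD$, and average over a
standard Gaussian vector $g$. This gives $\int|D-\bar D|\,d\mu_t\le C$, where
$\bar D=\int D\,d\mu_t$. By \eqref{moment}, $|\bar D|\le C$. So there is a set $\Omega$
with $\mu_t(\Omega)\geq1/2$ on which $|D|\le C$.

Let $\nu$ be $\mu_t$ conditioned on $\Omega$, and let $\nu'$ be its image under $T$.
Then $W_2(\nu,\nu')\le C$. Since $\nu\le2\mu_t$ and $\nu'\le2\mu_1$,
Theorems~\ref{TKLS} and \ref{Ttrans}(b) bound $W_2(\mu_t,\nu)$ and $W_2(\nu',\mu_1)$ by
$C$. Thus $W_2(\mu_t,\mu_1)\le C$, and this is (a) because $T$ is optimal.
\qed

\mn
\emph{Proof of Lemma~\ref{Llayer}.}
We will show that, for any smooth $f$ and $\tau\in[0,1/2]$,
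\begin{equation}\label{section}
\int|f(\tau,\cdot)|\,d\mu_\tau\le\int|f(0,\cdot)|\,d\mu_0+C\tau^{1/4}\|f\|_{H^1}.
\end{equation}
Multiplying by $\rho(\tau)\le1$ and integrating over $[0,\eps]$ gives an inequality
that extends to $H^1(\K)$, by density of smooth functions and continuity of the trace.
The lemma follows.

To prove \eqref{section}, assume $\|f\|_{H^1}=1$. For $t\in[0,1/2]$, choose $Y$
according to $\mu_t$, and consider the straight path
\[
Z_\tau=(t+\tau,\ T_{\tau/(1-t)}(Y)),\qquad0\le\tau\le1/2 .
\]
By Lemma~\ref{Lmove}(a), its velocity has second moment at most $C$. By
Lemma~\ref{Lmove}(b) and \eqref{rho},
\begin{equation}\label{occupy}
\int_0^{1/2}\E g(Z_\tau)\,d\tau\le C\,\E g(X)\qquad\text{for all } g\geq0 .
\end{equation}
Taking $g=|\nabla f|^2$ and using Cauchy--Schwarz, we get
\begin{equation}\label{path}
\E|f(Z_\tau)-f(Z_0)|\le C\sqrt\tau .
\end{equation}

We claim that small parts of a section contribute little:
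\begin{equation}\label{unif}
\text{if $0\le\nu\le\mu_t$ and $\nu$ has mass $p$, then }\
\int|f(t,\cdot)|\,d\nu\le Cp^{1/4}.
\end{equation}
Indeed, let $\nu=h\mu_t$, so that $0\le h\le1$ and $\E h(Y)^2\le p$. For
$0<\theta\le1/2$, \eqref{path} and \eqref{occupy} (with $g=f^2$) give
\[
\E[|f(Z_0)|h(Y)]\le C\sqrt\theta+\frac1\theta\int_0^\theta\E[|f(Z_\tau)|h(Y)]\,d\tau
\le C\sqrt\theta+C\sqrt{p/\theta}.
\]
The choice $\theta=\sqrt p/2$ proves \eqref{unif}.

Now take the path with $t=0$, and let $\nu_\tau$ be the law of $T_\tau(Y)$. By
Lemma~\ref{Lmove}(b) we may write $\mu_\tau=e^{-C\tau}\nu_\tau+\nu$, where
$0\le\nu\le\mu_\tau$ and $\nu$ has mass at most $C\tau$. Applying \eqref{path} to the
first part, and \eqref{unif} (at level $\tau$) to the second, gives \eqref{section}.
\qed

\section{Clusters}\label{Clusters}

We write walls as $s_i=\ell_i+\ip{a_i}{\cdot}$, with $|a_i|=1$, and use $\rho_i$ for
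their densities.

\begin{lemma}\label{Lcluster}
For each $\gamma>0$ there is an $N_\gamma$, depending only on $A$ and $\gamma$, such
that for every unit vector $u$, at most $N_\gamma$ distinct $A$-hard walls have
$|\ip{a_i}u|\geq\gamma$.
\end{lemma}

The reason is that a component common to many walls would be nearly independent of the
rest of each wall, and would smooth out the jump of $\rho_i$ at $0$. Nearly parallel
walls need a separate argument.

\begin{claim}\label{Clpar}
There are $k_0$ and $\beta>0$, depending only on $A$, such that among any $k_0$
distinct $A$-hard walls some two have $|a_i-a_j|>\beta$.
\end{claim}

\nin
\emph{Proof.}
The function $S(t)=\pr(\min_is_i\geq t)$ is log-concave with $S(0)=1$. The walls
define distinct facets, so $\pr(s_i<t,\ s_j<t)=o(t)$ as $t\downarrow0$ when $i\ne j$.
Hence $S'(0+)=-\sum\rho_i(0)\le-ck_0$, and $S(1/2)\le e^{-ck_0/2}$. Choose $k_0$ so that
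this is less than $1/(2e)$.

Suppose that all $|a_i-a_j|\le\beta$. By Lemma~\ref{L1d}(b) and Chebyshev's Inequality,
with probability at least $1/e-4k_0\beta^2$ we have $\ip{a_1}X\geq0$ and
$|\ip{a_i-a_1}X|\le1/2$ for all $i$. On this event every $s_i$ is at least
$\ell_i-1/2\geq1/2$. For small $\beta$ this is a contradiction.
\qed

\mn
\emph{Proof of Lemma~\ref{Lcluster}.}
Let $k\geq k_0$ be large in terms of $A$ and $\gamma$. Suppose that sufficiently many
walls have $|\ip{a_i}u|\geq\gamma$. By Ramsey's Theorem, after possibly replacing $u$ by
$-u$, there are $k$ of them and a $\kappa\geq-1$ such that
\[
\ip{a_i}u\geq\gamma\qquad\text{and}\qquad
\kappa\le\ip{a_i}{a_j}\le\kappa+1/k\quad(i\neq j).
\]
By Claim~\ref{Clpar}, $1-\kappa\geq\beta^2/2$.

Let $\bar a=k^{-1}\sum a_i$ and $z_i=a_i-\bar a$. Then $|\bar a|\geq\gamma$. The Gram
matrix of the $z_i$ is $(1-\kappa)\Pi+\Pi M\Pi$, where $\Pi$ is orthogonal projection of
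$\R^k$ onto the vectors with sum zero, and $M$ has entries in $[0,1/k]$. So this Gram
matrix has operator norm at most $3$, and, since $k$ is large,
\[
|z_i|^2\geq(1-\kappa)(1-1/k)-4/k\geq\beta^2/4 .
\]

Put $U=\ip{\bar a}X$ and $Y_i=\ell_i+\ip{z_i}X$, so that $s_i=U+Y_i$. Let $I$ be uniform
on $\{1,\ldots,k\}$ and independent of $X$. We compare
\[
S=U+Y_I\qquad\text{with}\qquad S'=U+Y',
\]
where $Y'$ is a copy of $Y_I$ that is independent of $U$.

The characteristic functions of $S$ and $S'$ at $\tau$ differ by at most the standard
deviation of $k^{-1}\sum_je^{\mathrm i\tau Y_j}$. As a function of $X$, this average has
squared gradient at most $3\tau^2/k$. So by Theorem~\ref{TKLS} the difference is at most
$|\tau|\sqrt{3K/k}$. By Fourier inversion, for every smooth compactly supported $\phi$,
\begin{equation}\label{fourier}
|\E\phi(S)-\E\phi(S')|\le C_\phi/\sqrt k,
\end{equation}
where $C_\phi$ depends only on $\phi$.

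Fix a smooth $b\geq0$, supported in $(0,1)$, with $\int b=1$. For $0<\eps\le1$ take
$\phi(t)=b(t/\eps)-b(t/\eps+1)$. Since $S\geq0$, \eqref{rho} gives $\E\phi(S)\geq c\eps$.

On the other hand, by Lemma~\ref{L1d}(a) the density of $U$ has total variation at most
$2/\gamma$, and the density of $Y'$ is at most $2/\beta$. So the density of $S'$ is
Lipschitz with constant $4/(\beta\gamma)$, and $|\E\phi(S')|\le4\eps^2/(\beta\gamma)$.
Taking $\eps$ small and then $k$ large contradicts \eqref{fourier}.
\qed

\section{Stiffness}\label{Stiff}

We can now prove Theorem~\ref{TWall}. Let $\Lambda$ be the largest eigenvalue of the Gram
matrix of $a_1,\ldots,a_m$. Since $\Var(\sum t_is_i)=|\sum t_ia_i|^2$ and
$\Var(s_i)=1$, we must show that $\Lambda\le C$. We have
\begin{equation}\label{bessel}
\sum_i\ip{a_i}v^2\le\Lambda|v|^2\qquad\forall v\in\R^n ,
\end{equation}
with equality for some unit vector $u$. Set $u_i=\ip{a_i}u$, so that
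$\sum u_i^2=\Lambda$.

We will modify each $s_i$ by a function whose derivative lives in a thin layer at the
wall. The next claim is where the jump of $\rho_i$ at $0$ is used.

\begin{claim}\label{Clchi}
For every $0<\eps\le c$ and every $i$ there is a smooth $\chi_i$, vanishing on
$[\eps,\infty)$, such that
\[
\E\chi_i(s_i)=1,\qquad\E\chi_i'(s_i)=0,\qquad\text{and}\qquad
|\chi_i|\le C/\eps,\quad|\chi_i''|\le C/\eps^3\ \text{ on }[0,\infty).
\]
\end{claim}

\nin
\emph{Proof.}
Let $b$ be as in Section~\ref{Clusters}, and let $\alpha(t)=\int_t^\infty b$. We look for
$\chi_i$ of the form
\[
\chi_i(t)=p\,\eps^{-1}b(t/\eps)+q\,\alpha(t/\eps).
\]
Put $\theta=\int\eps^{-1}b(t/\eps)\rho_i(t)\,dt$. By \eqref{rho} we have
$\theta\in[c,1]$, and
\[
\E\chi_i(s_i)=p\theta+q\theta_1,\qquad\E\chi_i'(s_i)=p\theta_2-q\theta,
\]
where $0\le\theta_1\le\eps$, and $\theta_2=-\int\eps^{-1}b(t/\eps)\rho_i'(t)\,dt$ satisfies
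$|\theta_2|\le C$. This linear system for $(p,q)$ has determinant of absolute value at
least $c^2-C\eps$. So for small $\eps$ it has a solution with $|p|,|q|\le C$.
\qed

\medskip
Let $\psi_i$ be an antiderivative of $\chi_i$, and consider the smooth function
\[
\Phi=\sum_iu_i\,(s_i-\psi_i(s_i)).
\]
We bound its variance from below and from above.

\mn
\emph{Lower bound.}
Let $\zeta$ be the field of Lemma~\ref{Lfield} for $u$, and let $f_i=\ip{a_i}\zeta$. Then
$f_i$ has trace zero on the facet $\{s_i=0\}$. Applying \eqref{bessel} to $\zeta$ and to
each of its partial derivatives gives
\[
\sum_i\|f_i\|_{H^1}^2\le(K+1)\Lambda .
\]
By \eqref{stein} and Lemma~\ref{Llayer},
\[
|\E[\ip uX\psi_i(s_i)]|=|\E[\chi_i(s_i)f_i]|\le C\eps^{1/4}\|f_i\|_{H^1}.
\]
Since $\E[\ip uXs_i]=u_i$, Cauchy--Schwarz gives
\[
\E[\ip uX\Phi]\geq\Lambda-C\eps^{1/4}\sum_i|u_i|\,\|f_i\|_{H^1}
\geq(1-C\eps^{1/4})\Lambda .
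\]
Fix $\eps$, depending only on $A$, so that the right side is at least $\Lambda/2$. As
$\ip uX$ has mean $0$ and variance $1$, it follows that
\begin{equation}\label{low}
\Var(\Phi)\geq\Lambda^2/4 .
\end{equation}

\mn
\emph{Upper bound.}
We have
\[
\nabla\Phi=\sum u_i(1-\chi_i(s_i))\,a_i,\qquad
\nabla^2\Phi=-\sum u_i\chi_i'(s_i)\,a_i^{\otimes2},\qquad
\nabla^3\Phi=-\sum u_i\chi_i''(s_i)\,a_i^{\otimes3}.
\]
By Claim~\ref{Clchi}, the first two have mean zero. So we may apply Theorem~\ref{TKLS} in
turn to $\Phi$, to its first partial derivatives and to its second partial derivatives.
Recalling that $\eps$ is now fixed, we obtain
\[
\Var(\Phi)\le K^3\,\E\|\nabla^3\Phi\|^2
\le C\sum_{i,j}|u_i||u_j|\,|\ip{a_i}{a_j}|^3
\le C\Lambda\max_i\sum_j|\ip{a_i}{a_j}|^3 .
\]
Let $\gamma>0$. In the last sum, the terms with $|\ip{a_i}{a_j}|\geq\gamma$ contribute at
most $N_\gamma$, by Lemma~\ref{Lcluster}. The others contribute at most $\gamma\Lambda$, by
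\eqref{bessel}. With \eqref{low}, this gives
\[
\Lambda\le C_1(N_\gamma+\gamma\Lambda),
\]
where $C_1$ depends only on $A$. Taking $\gamma=1/(2C_1)$, we conclude that
$\Lambda\le2C_1N_\gamma$.
\qed

\section{Examples}\label{Examples}

The first example shows how much Theorem~\ref{TNet} can improve on Theorem~\ref{TWin}. For
$d,m\geq2$, let $P_{m,d}$ be the set $\{z\in\Z^d:1\le\sum z_i\le m\}$ taken modulo the
lattice $\{v\in m\Z^d:\sum v_i=0\}$, with cover relations $z\lessdot z+e_i$. It has $m$
levels, each of size $m^{d-1}$.

\begin{Ex}\label{Egrid}
Fix $d$. Every $x\in P_{m,d}$ has $\Win(x)=\Theta(1/m)$, while $\Var(F(x))$ is
$O(m^{-2}\log m)$ if $d=2$ and $\Theta(m^{-2})$ if $d\geq3$.
\end{Ex}

\nin
\emph{Proof.}
Translations act transitively on each level. Permuting the coordinates about a given
element permutes its upper covers transitively, and likewise its lower covers. So every
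cover is $(1/d)$-tight.

Write $e(\cdot)$ for the number of linear extensions. Each level meets every maximal chain,
so by \cite{EHS} the numbers $e(P-x)$, for $x$ in a level, sum to $e(P)$. Thus
$e(P)/(|P|\,e(P-x))=1/m$, and $1/m\le\Win(x)\le2/m$ by \cite[Lemma~5.3]{AK}.

From $x$, follow a random upward path whose steps are chosen by a P\'olya urn with $d$
colors, and on reaching the top level step to $o$. After $k<m$ upward steps the path is
uniform on $\binom{k+d-1}{d-1}$ distinct elements. The associated unit flow therefore gives
\[
\Res_{1/d}(x,o)\le\frac4{m^2}\sum_{k<m}\binom{k+d-1}{d-1}^{-1}.
\]
Now apply Theorem~\ref{TNet} and \eqref{lower}.
\qed

\begin{Ex}\label{Ebip}
Theorem~\ref{TNet} becomes false if all covers are included in the network.
\end{Ex}

\nin
\emph{Proof.}
Let $P$ consist of two antichains of size $m$, one entirely below the other. Every window is
$\Theta(1)$, and so is every variance, by \eqref{lower}. But in the network of all covers,
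the effective resistance from any element to $o$ is $O(1/m)$.
\qed

\section{Problems}\label{Problems}

Theorem~\ref{TWall} ignores the facets that are not hard. We suspect that every facet
contributes, with weight $\rho(0)\,\E s$. This weight is at most $1$ by
Lemma~\ref{Lsmall}, and is bounded below for hard walls by \eqref{rho}.

\begin{conj}\label{Call}
There is a universal $C$ such that, if $s_1,\ldots,s_m$ define the facets of a polytope, then
\[
\Var\Big(\sum t_is_i\Big)\le C\sum t_i^2\,\frac{\E s_i}{\rho_i(0)}\qquad
\text{for all real } t_1,\ldots,t_m .
\]
\end{conj}

\nin
For an $n$-element poset and the wall $F(y)-F(x)$, the value $\rho(0)$ is $n$ times the
probability that $y$ immediately follows $x$. So Conjecture~\ref{Call} would give a version of
Theorem~\ref{TNet} with no tightness hypothesis.

We have said nothing about matching lower bounds.

\begin{question}
In Theorem~\ref{TLip}, is $\Cov(\vp)\succeq c\,\Gamma$ for some $c=c(\Delta)>0$?
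\end{question}

Finally, Example~\ref{Egrid} relies on symmetry to find tight covers. We do not know how to
find enough of them in an ordinary box.

\begin{question}
Let $x$ be the central element of the product of three chains of odd size $m$. Is
$\Var(F(x))=O(m^{-2})$?
\end{question}

\end{document}
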